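\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbD}{\mathbb D}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
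\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\pagestyle{plain}

\title{Quotients of period domains with no compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arithmetic quotients of non-classical period domains are known not to be algebraic, or even open in a space of Fujiki class $\mc C$. This leaves open whether they can be compactified as complex spaces. We show that in general they cannot: infinitely many period domains of weight two have arithmetic quotients which are not Zariski open in any compact complex space. For every non-classical flag domain of a simple group, we also show that a noncompact quotient has no compactification with K\"ahler boundary and, in the arithmetic case, none compatible with its o-minimal structure. Both obstructions come from the monodromy around the boundary.
\end{abstract}

\maketitle
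\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected, noncompact, simple adjoint Lie group with a compact Cartan subgroup. A \emph{flag domain} $D=G/V$ is an open $G$-orbit with compact isotropy in a flag variety $\check D=G_\bbC/Q$. The main examples are the period domains of Hodge theory. Let $K\supseteq V$ be a maximal compact subgroup. One calls $D$ \emph{classical} if $G/K$ is Hermitian and $D\to G/K$ is holomorphic or antiholomorphic. In weight at least two, most period domains are non-classical.

Fix a torsion-free discrete subgroup $\Gamma\subseteq G$, and put $X=\Gamma\backslash D$. By a \emph{compactification} of $X$ we mean a compact complex space $\ovl X$ containing $X$ as a dense open subset, with analytic complement $Y$. When $D$ is Hermitian symmetric and $\Gamma$ is arithmetic, Baily and Borel \cite{BB} constructed one. Griffiths \cite[\S9]{Griffiths} raised the problem of adding points at infinity to $X$ in general. The theory of Kato and Usui \cite{KU} does this, but in the non-classical case it yields only partial compactifications, which have ``slits'' and need not be complex spaces.

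Can $X$ be compactified at all? Griffiths, Robles and Toledo \cite{GRT} showed that a non-classical arithmetic quotient is not algebraic. This does not decide the question, since the compact quotients are not algebraic either. Our first theorem gives a negative answer, with no hypothesis on $\ovl X$.

\begin{mainthm}\label{thm:A}
Suppose that the Lie algebra of $G$ is $\mf{so}(4,n)$ with $n\geq 3$, or the split form of $\mf g_2$, and that $\Gamma$ is arithmetic of $\bbQ$-rank two. Then for every flag domain $D$ of $G$, the manifold $\Gamma\backslash D$ has no compactification.
\end{mainthm}

\begin{corollary}\label{cor:examples}
Let $D$ be the period domain of weight two with $h^{2,0}=2$ and $h^{1,1}=n$, where $n=3$ or $n\geq4$ is even. Then $D$ has an arithmetic quotient with no compactification. For $n=3,4$ one can take $\Gamma$ to have finite index in the automorphism group of a polarized lattice.
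\end{corollary}

Our second obstruction applies to all non-classical domains. Let
\[ p\colon X\longrightarrow S=\Gamma\backslash G/K \]
be the projection. Its fibers $F_s$ are compact complex submanifolds of $X$, called \emph{base cycles}.

\begin{mainthm}\label{thm:B}
Let $D$ be non-classical, and let $\ovl X$ be a compactification of $X$, with any Hermitian metric. Then $\vol(F_s)\to\infty$ as $s$ leaves every compact subset of $S$.
\end{mainthm}

For arithmetic $\Gamma$, Bakker, Klingler and Tsimerman \cite{BKT} gave $X$ an o-minimal structure by means of Siegel sets. A compact complex space has a canonical $\bbR_{\mathrm{an}}$-definable structure \cite{BakkerMullane}. Call $\ovl X$ \emph{tame} if the restriction of $D\to\ovl X$ to each Siegel set is definable in some o-minimal expansion of $\bbR_{\mathrm{an}}$. Baily--Borel compactifications are tame \cite{KUY}, and their boundaries are projective. Neither property can occur in the non-classical case.

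\begin{mainthm}\label{thm:C}
Let $D$ be non-classical, and suppose that $X$ is noncompact.
\begin{enumerate}
\item $X$ has no compactification whose boundary $Y$ is a K\"ahler space. In particular, it cannot be compactified by adding a projective variety.
\item If $\Gamma$ is arithmetic, then $X$ has no tame compactification.
\end{enumerate}
\end{mainthm}

\begin{remark}
Part (1) assumes nothing about the K\"ahler geometry of $\ovl X$ itself. Outside the cases of Theorem~\ref{thm:A}, we do not exclude a compactification which is not tame and has non-K\"ahler boundary.
\end{remark}

\subsection{Previous work}

Carlson and Toledo \cite{CT} proved that compact non-classical quotients are not K\"ahler. An observation of Koll\'ar, recorded in \cite{GRT}, shows that $X$ is not Zariski open in a space of Fujiki class $\mc C$ when $\Gamma$ is infinite and finitely generated. For lattices, Liu and Shen \cite{LiuShen} extended this to arbitrary open embeddings. These theorems hold equally for compact quotients, so they concern K\"ahler geometry rather than the ends of $X$. We know of no earlier obstruction to compactifications outside class $\mc C$.

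Section~\ref{sec:topology} is a relative of Gromov's vanishing theorem for amenable covers \cite{Gromov}, and of the $F$-structures of Cheeger and Gromov \cite{CG}. The incidence divisors and trace functions of Section~\ref{sec:incidence} come from Barlet--Koziarz \cite{BK} and Huckleberry--Wolf \cite{HW}. They were used by Fels--Huckleberry \cite{FH}, together with a reduction to $\SL_2$, and by Huckleberry \cite{Huckleberry}, to prove that cycle spaces are hyperbolic. Dembner \cite[\S\S5.2, 7.1]{Dembner} obstructed definable compactifications of Riemann surfaces by showing that a bounded argument restricts the monodromy of a function around a puncture. We use that technique in Section~\ref{sec:cycles}.

\subsection{Outline}

Section~\ref{sec:topology} gives a group-theoretic criterion for $X$ to have no compactification. Section~\ref{sec:centralizers} verifies it, proving Theorem~\ref{thm:A} and Corollary~\ref{cor:examples}. The next two sections are independent of these. Section~\ref{sec:incidence} attaches a divisor to each cycle in $D$, and Section~\ref{sec:cycles} uses these divisors to prove Theorems~\ref{thm:B} and~\ref{thm:C}. Section~\ref{sec:comments} discusses the hypotheses.

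\subsection*{Conventions}

Complex spaces are reduced, and homology has rational coefficients. We write $\mf g=\mf k\oplus\mf p$ for the Cartan decomposition, $G=KAN$ for an Iwasawa decomposition, and $\mf s=\mf a\oplus\mf n$. The base point of $D$ is $o$, and $F=Ko=K_\bbC o$. Throughout,
\[ q=\dim_\bbC F,\qquad d=\dim_\bbR G/K=\dim\mf s. \]
For the basic theory of analytic families of cycles we refer to \cite{BM}.

\section{Some topology at infinity}\label{sec:topology}

The proof of Theorem~\ref{thm:A} has three steps.
\begin{enumerate}
\item If $Y$ is a normal crossing divisor, then its link is assembled from torus bundles. The meridians are central in the fundamental group of each piece.
\item After cutting by $c_1(\ovl X)^q$, the link maps with nonzero degree to the Borel--Serre boundary of $S$.
\item In $\bbQ$-rank two this boundary is aspherical, and the centralizers in its fundamental group are too small to carry the fundamental class.
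\end{enumerate}
This section treats the first two steps.

\begin{definition}
A group $\Pi$ is \emph{$d$-thin} if the following holds for all $r\geq1$: whenever the center of a subgroup $H\subseteq\Pi$ contains $\bbZ^r$, we have $H_j(H)=0$ for $j\geq d-r$.
\end{definition}

\subsection{Links of divisors}

Let $Y=\bigcup Y_i$ be a simple normal crossing divisor in a compact complex manifold $Z$. For a nonempty set $\sigma$ of indices, write $Y_\sigma=\bigcap_{i\in\sigma}Y_i$.

\begin{proposition}\label{prop:link}
Let $\Pi$ be $d$-thin, let $U_0$ be a neighborhood of $Y$, and let $f\colon U_0\setminus Y\to B\Pi$ be continuous. Let $M\subseteq Z$ be a closed real submanifold of dimension $d$, transverse to every $Y_\sigma$. Then $M\cap Y$ has a neighborhood $U\subseteq M\cap U_0$ such that
\[ f_*\colon H_{d-1}(U\setminus Y)\longrightarrow H_{d-1}(\Pi) \]
is zero.
\end{proposition}

\begin{proof}
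Triangulate $M$ so that each $M\cap Y_i$ is a subcomplex. After subdividing, $M\cap Y$ is a full subcomplex, and the open star of each of its vertices lies in a polydisk $P\subseteq U_0$ in which $Y$ is a union of coordinate hyperplanes. Let $U$ be the union of these stars. Order the vertices, and also the indices $i$.

For a simplex $s$ of $M\cap Y$, put
\[ \tau(s)=\{i:s\subseteq Y_i\},\qquad O_s=\St(s)\setminus Y. \]
By transversality, $O_s$ is connected and
\begin{equation}\label{eq:dim}
\dim s\leq d-2|\tau(s)|.
\end{equation}
The image of $\pi_1(O_s)$ in the abelian group $\pi_1(P\setminus Y)$ is generated by the meridians of the $Y_i$ with $i\in\tau(s)$. Indeed, these meridians occur by transversality, while the equation of any other $Y_j$ has no zero on the contractible set $\St(s)$.

Let $\tilde O\to U\setminus Y$ be the principal $\Pi$-bundle defined by $f$. Form the $\Delta$-complex $\mc N$ with one simplex over $s$ for each component of the preimage of $O_s$, the face maps being given by inclusion. Then $\Pi$ acts on $\mc N$. The stabilizer of a simplex over $s$ is generated by commuting elements $\gamma_i$, $i\in\tau(s)$, the monodromies of the meridians. The element $\gamma_i$ depends equivariantly on the simplex, and is unchanged on passing to a face.

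Let $\mc N_\sigma$ be the subcomplex lying over $M\cap Y_\sigma$, and let $c$ be one of its connected components. The elements $\gamma_i$ with $i\in\sigma$ are then constant along $c$. They therefore lie in the center of the stabilizer of $c$. Call the pair $(\sigma,c)$ \emph{independent} if they generate a group of rank $|\sigma|$, and \emph{dependent} otherwise. Define a chain complex
\[
E(\sigma,c)=\begin{cases}\bbQ\text{, in degree zero,}&\text{if $(\sigma,c)$ is independent},\\ C_*(c)&\text{if $(\sigma,c)$ is dependent}.\end{cases}
\]
Suppose that $\sigma'\subseteq\sigma$ and $c'\supseteq c$. If $(\sigma,c)$ is independent, so is $(\sigma',c')$. Hence inclusions and augmentations give compatible maps $E(\sigma,c)\to E(\sigma',c')$. Let $E$ be the total complex of the resulting Mayer--Vietoris double complex, in which $E(\sigma,c)$ is shifted up by $|\sigma|-1$.

Apply Mayer--Vietoris first to the cover of $\tilde O$ by preimages of vertex stars, and then to the cover of $\mc N$ by the $\mc N_{\{i\}}$. This factors the augmentation, in the derived category of $\bbQ[\Pi]$-modules, as
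\[ C_*(\tilde O)\longrightarrow C_*(\mc N)\longrightarrow E\longrightarrow\bbQ. \]
So $f_*$ factors through the hyperhomology group $H_{d-1}(\Pi,E)$. Each $E_k$ is a sum of permutation modules $\bbQ[\Pi/H]$. By Shapiro's lemma, it suffices to show that $H_{d-1-k}(H)=0$ for each summand.

If the summand comes from an independent pair, then $k=|\sigma|-1$ and the center of $H$ contains $\bbZ^{|\sigma|}$. Thinness gives the vanishing. Otherwise, it comes from a simplex over some $s$, belonging to a dependent pair $(\sigma,c)$. Here $\sigma\subseteq\tau(s)$, and $H$ is finitely generated abelian of rank less than $|\tau(s)|$. By \eqref{eq:dim},
\[ d-1-k=d-\dim s-|\sigma|\geq 2|\tau(s)|-|\sigma|\geq|\tau(s)|, \]
so the homology vanishes again.
\end{proof}

\subsection{A criterion}

\begin{corollary}\label{cor:criterion}
Suppose that $S$ is the interior of a compact manifold whose boundary $\partial S$ is nonempty, connected and aspherical. If $\pi_1(\partial S)$ is $d$-thin, then $X$ has no compactification.
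\end{corollary}

\begin{proof}
Suppose that $\ovl X$ exists. By resolution of singularities, we may take it smooth, with $Y$ a simple normal crossing divisor. Choose a $C^\infty$ section of $(\det T\ovl X)^{\oplus q}$ which is transverse to zero on $\ovl X$ and on every $Y_\sigma$. Its zero set $M$ is a closed oriented $d$-manifold transverse to the $Y_\sigma$.

The map $p\colon M\setminus Y\to S$ is proper. Counting zeros on a general fiber shows that its degree is
\[ \delta=\int_F c_1(\check D)^q. \]
This is positive, because $\det T\check D$ is ample.

Identify the end of $S$ with $\partial S\times(0,\infty)$, and let $f$ be the composition of $p$ with the projection to $\partial S$. Take $U$ as in Proposition~\ref{prop:link}. For a large regular value $t$, the closed manifold $M\cap p^{-1}(\partial S\times\{t\})$ lies in $U\setminus Y$, and maps to $\partial S$ with degree $\delta$. Thus $f_*$ is nonzero in degree $d-1$, a contradiction.
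\end{proof}

\section{Centralizers in rational rank two}\label{sec:centralizers}

In this section $G$ and $\Gamma$ are as in Theorem~\ref{thm:A}. Note that $d=4n$ for $\mf{so}(4,n)$.

\subsection{Abelian subalgebras}

We use the following facts of Mostow \cite{Mostow} and Vinberg \cite{Vinberg}. Call a connected linear group \emph{triangular} if it can be put in upper triangular form over $\bbR$. A triangular group fixes a point in every nonempty closed invariant subset of a real Grassmannian. In a real algebraic group, the maximal triangular subgroups are conjugate, and each is a complement to a maximal compact subgroup. In $G$ they are the conjugates of $AN$.

\begin{lemma}\label{lem:lie}
If $\mf b\subseteq\mf s$ is an abelian subalgebra of dimension $r\geq2$, then its centralizer in $\mf s$ has dimension at most $d-r-1$.
\end{lemma}

\begin{proof}
The counterexamples form a closed $AN$-invariant subset of a Grassmannian. We may therefore assume that $\mf b$ is an ideal of $\mf s$. It is then the sum of its intersections with $\mf a$ and with the restricted root spaces. If $h\in\mf b\cap\mf a$ were nonzero, then $\mf b$ would contain a root space not commuting with $h$. So $\mf b\subseteq\mf n$.

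We use Kostant's cascade of orthogonal roots \cite{Kostant}. In standard notation, with $\alpha$ the short simple root of $G_2$, the data are as follows.
\[
\begin{array}{c|c|c|c}
\mf g&\text{cascade}&\theta&\theta'\\ \hline
\mf{so}(4,n),\ n\geq4&e_1\pm e_2,\ e_3\pm e_4&e_1+e_2&e_1+e_3\\
\mf{so}(4,3)&e_1\pm e_2,\ e_3&e_1+e_2&e_1+e_3\\
\mf g_2&3\alpha+2\beta,\ \alpha&3\alpha+2\beta&3\alpha+\beta
\end{array}
\]
Here $\theta$ is the highest root, and $\theta'$ is the only root differing from it by a simple root. All roots in the table have multiplicity one, and the cascade is a basis of $\mf a^*$.

Choose $\mu\in\mf s^*$ which is nonzero on each cascade root space, and zero on $\mf a$ and on the other root spaces. The form $\mu([x,y])$ is nondegenerate. Indeed, it pairs $\mf a$ perfectly with the sum of the cascade root spaces, and it puts the remaining root spaces in dual pairs. For $\mf{so}(4,n)$ the pairs are $(e_1+\epsilon,e_2-\epsilon)$ with $\epsilon\in\{0,\pm e_3,\pm e_4\}$, and $(e_3,e_4)$, whenever these are roots. For $\mf g_2$ they are $(\beta,3\alpha+\beta)$ and $(\alpha+\beta,2\alpha+\beta)$. The centralizer of $\mf b$ lies in $\mf b^\perp$, which has dimension $d-r$. We must show that this inclusion is strict.

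The center of $\mf n$ is $\mf g_\theta$, and the center of $\mf n/\mf g_\theta$ is $\mf g_{\theta'}$. Since $r\geq2$, the ideal $\mf b$ contains both. But it does not contain all of the cascade root spaces. For $\mf{so}(4,n)$ it would then contain the noncommuting spaces $\mf g_{e_1-e_2}$ and $\mf g_{e_2+e_3}$, and for $\mf g_2$ it would contain $\mf g_\alpha$ and $\mf g_{\alpha+\beta}$.

Every cascade root has a nonzero coefficient in the expansion of $\theta'$. Hence some $h\in\mf a$ is killed by the cascade roots occurring in $\mf b$, but not by $\theta'$. This $h$ lies in $\mf b^\perp$ and does not centralize $\mf b$.
\end{proof}

\begin{corollary}\label{cor:cd}
If the center of $H\subseteq\Gamma$ contains $\Lambda\cong\bbZ^r$ with $r\geq2$, then $\cd H\leq d-r-1$.
\end{corollary}

\begin{proof}
Let $Z$ be the centralizer of $\Lambda$ in $G$, and let $T$ be a maximal triangular subgroup of $Z$. The quotient of $Z$ by a maximal compact subgroup is a Euclidean space of dimension $\dim T$, on which $H$ acts freely and properly. So $\cd H\leq\dim T$.

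The identity component of the Zariski closure of $\Lambda$ is the product of a compact torus and a triangular group. The latter has dimension at least $r$, since $\Lambda$ is discrete. It is central in $Z$, so it lies in $T$. Now conjugate $T$ into $AN$ and apply Lemma~\ref{lem:lie}.
\end{proof}

\subsection{Proof of Theorem~A}

By Borel and Serre \cite{BS}, $S$ is the interior of a compact manifold, and the $\Gamma$-cover of $\partial S$ admits an equivariant map to the rational Tits building which is a homotopy equivalence. In $\bbQ$-rank two the building is a connected graph, namely a thick generalized $m$-gon. Hence $\partial S$ is connected and aspherical, and $\Pi=\pi_1(\partial S)$ is an extension
\[ 1\longrightarrow\Phi\longrightarrow\Pi\longrightarrow\Gamma\longrightarrow1, \]
where $\Phi$ is the fundamental group of the building, a nonabelian free group. The group $\Pi$ acts on the universal covering tree of the building, with $\Phi$ acting by deck transformations. By Corollary~\ref{cor:criterion}, Theorem~\ref{thm:A} follows from the next statement.

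\begin{proposition}
The group $\Pi$ is $d$-thin.
\end{proposition}

\begin{proof}
Let $H\subseteq\Pi$ have a central subgroup $\Lambda\cong\bbZ^r$.

Suppose first that $r=1$. If $H$ had finite index, then $\Lambda$ would have trivial image in $\Gamma$, by the Borel density theorem. It would then be central in a finite-index subgroup of $\Phi$, which is impossible. So $H$ is the fundamental group of a noncompact aspherical $(d-1)$-manifold, and $H_j(H)=0$ for $j\geq d-1$.

Now let $r\geq2$. If $H\cap\Phi$ is trivial, then Corollary~\ref{cor:cd} applies. Otherwise, choose $1\neq\phi\in H\cap\Phi$. It translates an axis in the tree. Since $\Lambda$ commutes with $\phi$, it acts on this axis by translations. The kernel $\Lambda_0$ of this action has rank at least $r-1$. It embeds in $\Gamma$, because $\Phi$ acts freely.

The axis maps to a path without backtracking in the building. In such a path, the first and last of $m+1$ consecutive edges are opposite chambers. Thus the image of $\Lambda_0$ lies in two opposite minimal parabolic $\bbQ$-subgroups, and so in the centralizer of a maximal $\bbQ$-split torus. Its elements are therefore semisimple, and up to finite index it lies in the anisotropic part of this centralizer, which has real rank $\rk_\bbR G-2$. Since it is discrete and abelian, we get
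\[ 1\leq r-1\leq\rk\Lambda_0\leq\rk_\bbR G-2. \]
This is impossible for $\mf g_2$, and gives $r\leq3$ for $\mf{so}(4,n)$.

In the latter case, a nontrivial element of $\Lambda_0$ has nontrivial hyperbolic part in $G$. The image $\ovl H\subseteq\Gamma$ of $H$ centralizes this hyperbolic part, so it lies in a Levi subgroup of a maximal real parabolic. Such a subgroup has Lie algebra $\mf{gl}_k(\bbR)\oplus\mf{so}(4-k,n-k)$, with $1\leq k\leq\min(4,n)$. Hence
\[ \cd\ovl H\leq\tfrac12k(k+1)+(4-k)(n-k)\leq3n-2. \]
As $H\cap\Phi$ is free and $r\leq3\leq n$, we obtain $\cd H\leq3n-1\leq d-r-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
A connected component of this period domain is a flag domain for $\mf{so}(4,n)$, so we need only a $\bbQ$-form of rank two. The quadratic forms
\[ x^2+y^2-3z^2,\qquad x^2+y^2-3z^2-3w^2 \]
are anisotropic over $\bbQ_3$. Adding two hyperbolic planes gives forms of signatures $(4,3)$ and $(4,4)$, with Witt index two over $\bbQ$.

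For $n=4+2k$, take an indefinite quaternion division algebra over $\bbQ$, and a pure quaternion $j$ with $j^2<0$. Consider the skew-Hermitian form which is the sum of two hyperbolic planes and $k$ copies of $\langle j\rangle$. The last summand is definite, so the special unitary group has $\bbQ$-rank two. Its real Lie algebra is $\mf{so}(4,4+2k)$.
\end{proof}

\section{Incidence divisors}\label{sec:incidence}

From now on $G$ is arbitrary and $D$ is non-classical. We will need to control all deformations of $F$ in $D$, and these need not be translates of $F$. We do so by mapping them to a projective space.

\subsection{The construction}

Choose a Borel subgroup $B\subseteq G_\bbC$ containing $AN$, and let $\mc B=G_\bbC/B$. A \emph{Schubert variety} is the closure of a $B$-orbit in $\check D$.

\begin{lemma}[cf. \cite{HW}]\label{lem:schubert}
A Schubert variety of codimension greater than $q$ does not meet $D$.
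\end{lemma}

\begin{proof}
Since $D=AN\cdot F$, a $B$-orbit which meets $D$ contains some $x\in F$. We have $T_xD=\mf s\cdot x+T_xF$, so the orbit has codimension at most $q$.
\end{proof}

For a Schubert variety $\Sigma$ of codimension $q+1$, let
\[ \tilde\Sigma=\{(gB,x)\in\mc B\times\check D:x\in g\Sigma\}. \]
The projection $\pr_2\colon\tilde\Sigma\to\check D$ is a fiber bundle, with irreducible fibers of dimension $\dim\mc B-q-1$. For an effective $q$-cycle $C$ in $\check D$, it follows that
\[ I_\Sigma(C)=\pr_{1*}\pr_2^*C \]
is an effective divisor on $\mc B$, possibly zero. Let $I(C)$ be a fixed positive multiple of $\sum_\Sigma I_\Sigma(C)$, chosen so that $\mc O(I(F))$ is $G_\bbC$-linearized. By the Borel--Weil theorem,
\[ R=H^0(\mc B,\mc O(I(F))) \]
is an irreducible representation.

The Picard group of $\mc B$ is discrete, so $I(C)\in\bbP(R)$ for every deformation $C$ of $F$. The map $I$ is $G_\bbC$-equivariant. It is holomorphic on any analytic family of cycles with normal base, since such families are preserved by pullback along fiber bundles and by proper pushforward \cite{BM}.

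\subsection{The stabilizer}

The following is the only use of the assumption that $D$ is non-classical.

\begin{proposition}\label{prop:stabilizer}
The stabilizer of $I(F)$ in $G_\bbC$ has Lie algebra $\mf k_\bbC$.
\end{proposition}

\begin{proof}
Let $H\supseteq K_\bbC$ be the identity component of the stabilizer. We first show that $H$ preserves $F$.

Since Schubert classes span the homology of $\check D$, some Schubert variety $\Sigma'$ of codimension $q$ meets $F$. Its open cell is an affine space, whose complement $\partial\Sigma'$ is a union of Schubert varieties of codimension $q+1$. Let $\mc M$ be the normalization of the closure of $G_\bbC\cdot F$ in the Chow variety, and write $C_m$ for the cycle at $m\in\mc M$. Consider the Zariski open sets
\[ \mc M_1=\{m:eB\notin I(C_m)\},\qquad \mc M_2=\{m:C_m\cap\partial\Sigma'=\emptyset\}. \]
Both contain $F$, by Lemma~\ref{lem:schubert}.

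We claim that $\mc M_1\setminus\mc M_2$ has codimension at least two. Let $E$ be a prime divisor disjoint from $\mc M_2$. All its cycles meet some fixed component $\Sigma$ of $\partial\Sigma'$. A general translate of any $q$-cycle misses $\Sigma$, so $E$ is not $G_\bbC$-stable. It therefore meets the open orbit, and $\{g:gF\in E\}$ is a hypersurface in $G_\bbC$. For $g$ in this hypersurface, we have $g^{-1}B\in\pr_1(\pr_2^{-1}F)$. The irreducible set $\pr_1(\pr_2^{-1}F)$ thus has codimension exactly one, so it is the support of $I_\Sigma(F)$. It follows that $eB\in I(gF)$ whenever $gF\in E$. Hence $E$ is disjoint from $\mc M_1$, which proves the claim.

For $m\in\mc M_2$, the set $C_m\cap\Sigma'$ is a compact subvariety of the cell, so it is finite. Given a polynomial $f$ on the cell, sum its values over the zero-cycle $C_m\cdot\Sigma'$. This defines a holomorphic function on $\mc M_2$ \cite{BK,BM}. By the claim and normality, it extends to $\mc M_1$.

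The closure of $H\cdot F$ in $\mc M$ is compact and connected. It lies in $\mc M_1$, because $I$ is constant on it. All of our functions are therefore constant on this closure. Since they separate zero-cycles, we have $hF\cdot\Sigma'=F\cdot\Sigma'$ for $h\in H$ near the identity. Fix $x\in F\cap\Sigma'$. Then $h^{-1}x\in F$ for these $h$, and so for all $h\in H$. Thus $F\supseteq Hx\supseteq K_\bbC x=F$, and $H$ preserves $F$.

Now write $\mf h=\mf k_\bbC\oplus\mf m$, where $\mf m\subseteq\mf p_\bbC$ is $K$-stable. Since $Ho=K_\bbC o$, we have $\mf m\subseteq\mf k_\bbC+\mf q$. The algebra $\mf q$ contains a compact Cartan subalgebra, so it is stable under the Cartan involution. Hence $\mf m$ lies in $\mf q\cap\mf p_\bbC$, which has half the dimension of $\mf p_\bbC$. If $\mf m\neq0$, then $\mf p_\bbC$ is reducible, so $G/K$ is Hermitian and $\mf q\cap\mf p_\bbC$ is one of the two summands $\mf p^\pm$. This says that $D$ is classical.
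\end{proof}

\section{Degenerating cycles}\label{sec:cycles}

Let $v\in R^*$ be evaluation at $eB$, so that a section $w$ vanishes at $gB$ exactly when $\langle gv,w\rangle=0$. The group $N$ fixes $v$, and $A$ acts on it through the highest restricted weight $\lambda$. In particular, $Gv\subseteq\bbR_{>0}\cdot Kv$. So
\[ \Omega=\{[w]\in\bbP(R):\langle b,w\rangle\neq0\text{ for all }b\in Gv\} \]
is open and $G$-stable. By Lemma~\ref{lem:schubert}, we have $I(C)\in\Omega$ for every deformation $C$ of $F$ contained in $D$. Write $I(F)=[w_0]$, and let $\Omega_0$ be the component of $\Omega$ containing it. This is also $G$-stable.

By Proposition~\ref{prop:stabilizer}, $R$ is nontrivial, so $\lambda\neq0$. The restricted Weyl group $W$ acts irreducibly on $\mf a^*$, and therefore
\begin{equation}\label{eq:span}
\text{the differences $\nu\lambda-\lambda$, for $\nu\in W$, span $\mf a^*$.}
\end{equation}
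We choose representatives in $K$ for the elements of $W$.

\subsection{Functions with bounded argument}

\begin{lemma}\label{lem:argument}
For $b,b'\in Gv$, the function $\langle b,w\rangle/\langle b',w\rangle$ on $\Omega$ has a holomorphic logarithm $\ell_{b,b'}$ with bounded imaginary part.
\end{lemma}

\begin{proof}
Choose a semialgebraic path $b_t$ from $b'$ to $b$ in $Gv$. For $[w]\in\Omega$, the path $t\mapsto\langle b_t,w\rangle/\langle b',w\rangle$ starts at $1$ and avoids $0$. Continuing the logarithm along it defines $\ell_{b,b'}$. The set of $t$ at which the path is real varies semialgebraically with $w$, so its number of components is uniformly bounded. This bounds the argument.
\end{proof}

\begin{lemma}\label{lem:proper}
The map $G\to\Omega$, $g\mapsto g[w_0]$, is proper.
\end{lemma}

\begin{proof}
Since $G=KAK$ and $K$ fixes $[w_0]$, it suffices to consider $g=\exp h$ with $h\in\mf a$. Then
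\[ \operatorname{Re}\ell_{\nu v,v}(g[w_0])=(\lambda-\nu\lambda)(h)+\operatorname{Re}\ell_{\nu v,v}([w_0]). \]
If $g[w_0]$ stays in a compact set, then $h$ is bounded by \eqref{eq:span}.
\end{proof}

The next lemma produces a function with values in the \emph{lower} half-plane. This sign is what excludes unipotent monodromy.

\begin{lemma}\label{lem:lower}
Let $\xi\in\mf g$ be nonzero and nilpotent. There is a holomorphic function $\psi$ on $\Omega_0$ with $\operatorname{Im}\psi<0$ and $\psi\circ e^{\xi}=\psi+1$.
\end{lemma}

\begin{proof}
The statement is invariant under conjugation. By the theorems of Jacobson--Morozov and Mostow, we may assume that $\xi$ is the image of $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ under a homomorphism $\SL_2(\bbR)\to G$ which respects Cartan involutions and sends the diagonal subalgebra into $\mf a$.

The weights of $\SL_2$ on $R^*$ range from $-m$ to $m$, for some $m>0$. All restricted weights lie in the convex hull of $W\lambda$, so some $b=\nu v$ has weight $-m$. This vector generates an irreducible $\SL_2$-module of dimension $m+1$. For $[w]\in\Omega$, consider the polynomial
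\[ P_w(\zeta)=\langle e^{\zeta\xi}b,w\rangle. \]
It has no real roots, by the definition of $\Omega$. It has degree exactly $m$, because $\xi^mb$ is a nonzero multiple of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)b\in Gv$. So the number $a$ of its roots in the lower half-plane is constant on $\Omega_0$.

We compute $a$ at $w_0$. This is an eigenvector of $\SO(2)$, and so is the binary form which homogenizes $P_{w_0}$. Therefore
\[ P_{w_0}(\zeta)=c\,(\zeta+i)^a(\zeta-i)^{m-a},\qquad c\neq0, \]
and $w_0$ has $\SO(2)$-weight $\pm(m-2a)$. If $a=0$, this weight is extremal in $R$. Then $w_0$ is killed by one of the two root vectors of $\mf{sl}_2(\bbC)$ relative to $\mf{so}(2)$. These are nonzero elements of $\mf p_\bbC$, contradicting Proposition~\ref{prop:stabilizer}.

Thus $a\geq1$. Let $\psi([w])$ be the mean of the roots of $P_w$ in the lower half-plane. This is holomorphic, and the identity $P_{e^\xi w}(\zeta)=P_w(\zeta-1)$ gives the transformation rule.
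\end{proof}

\subsection{Monodromy around a puncture}

Let $\bbH$ be the upper half-plane.

\begin{proposition}\label{prop:monodromy}
Let $\gamma\in G$, and let $u\colon\bbH\to\Omega_0$ be holomorphic with $u(z+1)=\gamma u(z)$. Then $\gamma$ lies in a compact subgroup of $G$.
\end{proposition}

\begin{proof}
Write $\gamma=\gamma_e\gamma_h\gamma_u$ as a commuting product of elliptic, hyperbolic and unipotent elements. After conjugating, $\gamma_h\in A$.

Let $u(i)=[w_1]$. Since $Kv$ is compact, $|\langle b,w_1\rangle|$ is comparable to $\|b\|$ for $b\in Gv$. The function $\ell_{\nu v,v}\circ u$ takes values in a strip, and the hyperbolic distance from $i$ to $i+k$ is $O(\log k)$. The Schwarz--Pick lemma gives
\[ \log\frac{\|\gamma^{-k}\nu v\|}{\|\gamma^{-k}v\|}=O(\log k). \]
The powers of $\gamma_e\gamma_u$ and of its inverse grow polynomially, so the left side equals $k(\lambda-\nu\lambda)(\log\gamma_h)+O(\log k)$. By \eqref{eq:span}, we get $\gamma_h=1$.

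Suppose that $\gamma_u=e^\xi\neq1$. Take $\psi$ from Lemma~\ref{lem:lower}, and average it over the closure of the group generated by $\gamma_e$. We still have $\operatorname{Im}\psi<0$, and now $\psi\circ\gamma=\psi+1$. The function $z-\psi(u(z))$ is then periodic, so it descends to the punctured disk $\bbD^*$. Its imaginary part is positive, so its singularity is removable. But this imaginary part exceeds $\operatorname{Im}z$, which tends to infinity at the puncture. This contradiction shows that $\gamma=\gamma_e$.
\end{proof}

\subsection{Proof of Theorem~B}

Suppose that $s_j\to\infty$ in $S$, while $\vol(F_{s_j})$ stays bounded. By Bishop's compactness theorem, a subsequence of the $F_{s_j}$ converges in the Barlet space of $q$-cycles of $\ovl X$ \cite{BM}. Resolve the singularities of a neighborhood of the limit, and pass to a further subsequence. We obtain an analytic family $(C_t)$ over a connected manifold $T$, and points $t_j\to t_\infty$ with $C_{t_j}=F_{s_j}$.

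Let $T'\subseteq T$ be the set of $t$ such that $C_t$ meets $Y$, or such that the graph of the family fails to be smooth over $T$ at some point of $C_t$. It is analytic, by the proper mapping theorem. It contains no $t_j$, since a family of cycles is smooth near a smooth member of multiplicity one. After blowing up over $T'$ and shrinking, we may assume that $T$ is a polydisk and
\[ T^\circ=T\setminus T'=(\bbD^*)^k\times\bbD^l. \]

Over $T^\circ$ the family is a differentiable fiber bundle, whose fiber $F$ is simply connected. Its pullback to the universal cover of $T^\circ$ therefore lifts from $X$ to $D$, equivariantly for a homomorphism $\pi_1(T^\circ)\to\Gamma$. The cycles lying over the $t_j$ are $G$-translates of $F$. Applying $I$, we obtain an equivariant holomorphic map
\[ u\colon\bbH^k\times\bbD^l\longrightarrow\Omega_0. \]
By Proposition~\ref{prop:monodromy}, each of the $k$ monodromies lies in a compact subgroup. They are trivial, since $\Gamma$ is discrete and torsion-free. So $u$ descends to $T^\circ$.

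Each function $\ell_{b,b'}\circ u$ has bounded imaginary part, so it extends holomorphically to $T$. Since $Gv$ spans $R^*$, it follows that $u$ extends to a map $T\to\Omega$. Write $u(t_j)=g_j[w_0]$, where $g_j\in G$ represents $s_j$. These points converge in $\Omega$, so the $g_j$ are bounded by Lemma~\ref{lem:proper}. This contradicts $s_j\to\infty$. \qed

\subsection{Proof of Theorem~C}

\textbf{(1)}: Suppose that $Y$ has a K\"ahler form $\omega$, given by smooth strictly plurisubharmonic local potentials. Its class in $H^2(Y,\bbR)$ extends to a neighborhood $U$ of $Y$ in $\ovl X$. A \v Cech cocycle for this extension and a partition of unity give a closed $2$-form $\beta_0$ on $U$. By the \v Cech--de Rham comparison, $\omega=\beta_0|_Y+d\alpha$ for a smooth $1$-form $\alpha$ on $Y$. Extend $\alpha$ to $U$, and put $\beta=\beta_0+d\alpha$. Then $\beta$ is closed and restricts to $\omega$.

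Choose a proper ray $s(t)$ in $S$. For large $t$, the cycles $F_{s(t)}$ are homologous in $U\setminus Y$, so the integral of $\beta^q$ over them is constant. Let $\Theta$ be a weak limit of the normalized currents $[F_{s(t)}]/\vol(F_{s(t)})$ as $t\to\infty$. It is a closed positive current of bidimension $(q,q)$ and mass one, supported on $Y$. By Theorem~\ref{thm:B},
\[ \langle\Theta,\beta^q\rangle=0. \]

Stratify $Y$ by iterated singular loci. By the Skoda--El Mir theorem and the support theorem \cite[Chapter~III]{Demailly}, the part of $\Theta$ carried by each stratum is a positive current on that stratum. Since $\beta$ restricts to a positive $(1,1)$-form on every stratum, we have $\langle\Theta,\beta^q\rangle>0$. This is a contradiction.

\textbf{(2)}: Since $X$ is noncompact, some Siegel set contains the cycles $c(t)F$ for $t\geq1$, where $c$ is a semialgebraic curve in $G$ whose image in $S$ tends to infinity. If $\ovl X$ is tame, then the images of these cycles form a definable family of subsets of $\ovl X$, of real dimension $2q$. Cover $\ovl X$ by finitely many relatively compact charts. By o-minimal uniform finiteness and the Cauchy--Crofton formula \cite[Chapter~5]{YC}, the $2q$-dimensional volumes are bounded in each chart. This contradicts Theorem~\ref{thm:B}. \qed

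\section{Comments on the hypotheses}\label{sec:comments}

Theorems~\ref{thm:B} and~\ref{thm:C} fail for classical domains, as the Baily--Borel compactification shows. The failure is visible in Lemma~\ref{lem:lower}. For $D=\bbH$, the divisor $I(F)$ is supported at a single point of $\bbP^1$. For one of the two signs of $\xi$, all the roots of $P_{w_0}$ then lie in the upper half-plane, and this is the sign of the monodromy at a cusp of a modular curve.

The criterion of Corollary~\ref{cor:criterion} depends only on $S$. It can therefore never hold for an arithmetic group when $G/K$ is Hermitian, since $S$ itself then has a compactification. This excludes the period domains of odd weight, for which we have only Theorems~\ref{thm:B} and~\ref{thm:C}. In $\bbQ$-rank at least three the criterion fails for a different reason: the Borel--Serre boundary is no longer aspherical. We do not know whether any noncompact arithmetic quotient of a non-classical domain has a compactification.

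\end{document}
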